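\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Rough Metrics in the Fractional Calder\'on Problem]{Reconstruction of Rough Metrics in the Anisotropic Fractional Calder\'on Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

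\begin{document}

\begin{abstract}
We show that local measurements for the fractional Laplace--Beltrami operator on a closed manifold determine the order of the operator and the metric on the measurement set, even if the metric is only bounded and measurable. The reconstruction is explicit and Lipschitz stable in $L^\infty$. The same data determine the whole manifold up to isometry if it is a surface, or if the metric has an Osgood (for instance, log-Lipschitz) modulus of continuity. For the latter result we extend Tataru's unique continuation theorem to the Osgood class and give a version of the boundary control method which allows geodesics to branch.
\end{abstract}

\maketitle

\section{Introduction}

This article has two aims. The first is to remove the regularity assumptions from the ``boundary'' reconstruction theorem of Cheng and R\"uland \cite{CR25}. The second is to pass from the measurement set to the whole manifold for metrics which need not be Lipschitz.

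We first describe the set-up. Let $M$ be a closed, connected, smooth manifold of dimension $n\geq2$. A \emph{measurable metric} on $M$ is a measurable symmetric $2$-tensor $g$ with $\Lambda^{-1}g_0\leq g\leq\Lambda g_0$ a.e., for some smooth metric $g_0$ and some $\Lambda\geq1$. We write $P=-\Delta_g$ for the self-adjoint operator on $L^2(M,dV_g)$ associated with the form
\[
\E(u,v)=\int_M\langle du,d\bar v\rangle_g\,dV_g,\qquad u,v\in H^1(M).
\]
Its powers are defined spectrally, and negative powers are set to zero on the constants.

Let $O\subset M$ be open and non-empty. Fix a smooth positive measure $m$ on $O$ and write $dV_g=\rho\,dm$. We call a chart in $O$ \emph{adapted} if $dm=dx$ in it, so that $\rho=\sqrt{\det g}$. We put $\langle u,v\rangle=\int_Ou\bar v\,dm$, and we use the same symbol for the pairing of distributions with test functions. For $s\in(0,1)$ we consider three measurement operators:
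\begin{align*}
\bar L_{s,O}f&=P^{-s}(f/\rho)|_O, && f\in C^\infty_{c,\diamond}(O):=\Big\{f\in C_c^\infty(O):\int_Of\,dm=0\Big\},\\
\tilde L_{s,O}u&=\rho\,(P^su)|_O, && u\in C_c^\infty(O),\\
L_{s,O}f&=(P^{-s}f)|_O, && f\in C_c^\infty(O),\ \int_Of\,dV_g=0.
\end{align*}
The second line means $\langle\tilde L_{s,O}u,\psi\rangle=(P^{s/2}u,P^{s/2}\psi)_{L^2(M,dV_g)}$ for $\psi\in C_c^\infty(O)$. When we compare two manifolds, $O$ is an open submanifold of both, and equality of operators includes equality of their domains.

Feizmohammadi, Ghosh, Krupchyk and Uhlmann \cite{FGKU21} proved that $L_{s,O}$ determines a smooth $(M,g)$ if $g|_O$ is known. Cheng and R\"uland \cite{CR25} introduced the weighted operators. They reconstructed $g|_O$ from $\bar L_{s,O}$ for $g\in C^4$, and from $\tilde L_{s,O}$ for $g\in C^2$. Our first result shows that no regularity is needed.

In an adapted chart around $x_0\in O$, fix a real $\eta\in C_c^\infty(B_1)$ with $\int\eta^2dx=1$. For $\alpha\in\mathbb S^{n-1}$ and large $N$ set
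\begin{equation}\label{eq:data}
u_N(x)=N^{\frac n4}\eta\big(\sqrt N(x-x_0)\big)e^{iN\alpha\cdot x},\qquad f_N=\frac1{iN}\,\alpha\cdot\nabla u_N\in C^\infty_{c,\diamond}(O).
\end{equation}
These functions depend neither on $g$ nor on $s$.

\begin{thm}[Boundary reconstruction for measurable metrics]\label{thm:local}
Let $g$ be a measurable metric, let $s\in(0,1)$ and let $x_0\in O$ be a Lebesgue point of $g$. Put $G=\det(g(x_0))^{\frac1{2s}}g(x_0)^{-1}$. Then for every $\alpha\in\mathbb S^{n-1}$
\[
\lim_{N\to\infty}N^{2s}\langle\bar L_{s,O}f_N,f_N\rangle=(G\alpha\cdot\alpha)^{-s},\qquad
\lim_{N\to\infty}N^{-2s}\langle\tilde L_{s,O}u_N,u_N\rangle=(G\alpha\cdot\alpha)^{s}.
\]
\end{thm}

The rate in $N$ gives $s$, the limits give $G$, and then
\begin{equation}\label{eq:invert}
g(x_0)=(\det G)^{\frac1{n-2s}}\,G^{-1}.
\end{equation}
Uniqueness follows, also for the unweighted operator of \cite{FGKU21}.

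\begin{cor}\label{cor:unique}
Let $g_j$ be a measurable metric on $M_j\supset O$ and let $s_j\in(0,1)$, $j=1,2$. Assume that
\begin{equation}\label{eq:equal}
\bar L^1_{s_1,O}=\bar L^2_{s_2,O}\quad\text{or}\quad\tilde L^1_{s_1,O}=\tilde L^2_{s_2,O}\quad\text{or}\quad L^1_{s_1,O}=L^2_{s_2,O}.
\end{equation}
Then $s_1=s_2$ and $g_1=g_2$ a.e.\ in $O$.
\end{cor}

To state stability, let $g_0$ be a smooth metric on $M_1$ and take $m=V_{g_0}$. Put
\[
\|T\|_{\pm s}=\sup_f\frac{|\langle Tf,f\rangle|}{\langle(-\Delta_{g_0})^{\pm s}f,f\rangle},
\]
where $f\neq0$ ranges over the domain of $T$. Up to a constant, this is at most the operator norm of $T$ from $\tilde H^{\pm s}(O)$ to $H^{\mp s}(O)$.

\begin{cor}\label{cor:stab}
Let $g_j$ be a measurable metric on $M_j\supset O$ with $\Lambda^{-1}g_0\leq g_j\leq\Lambda g_0$ on $O$, $j=1,2$. Then, with $C=C(n,s,\Lambda)$ and norms of tensors taken with respect to $g_0$,
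\[
\|g_1-g_2\|_{L^\infty(O)}\leq C\min\big\{\|\bar L^1_{s,O}-\bar L^2_{s,O}\|_{-s},\ \|\tilde L^1_{s,O}-\tilde L^2_{s,O}\|_{s}\big\}.
\]
\end{cor}

We turn to the global problem. An \emph{Osgood modulus} is a continuous non-decreasing function $\omega$ on $[0,\infty)$ which vanishes exactly at $0$ and satisfies
\begin{equation}\label{eq:osgood}
\int_0^1\frac{d\ell}{\omega(\ell)}=\infty.
\end{equation}
An \emph{Osgood metric} is a metric which, in some chart around each point, satisfies $|g(x)-g(y)|\leq\omega(|x-y|)$ for such an $\omega$. Lipschitz and log-Lipschitz metrics are examples.

\begin{thm}[Global uniqueness]\label{thm:global}
Let $g_j$ be a measurable metric on $M_j\supset O$ and let $s_j\in(0,1)$, $j=1,2$. Assume that
\begin{itemize}
\item[(i)] $n=2$, or
\item[(ii)] $g_1$ and $g_2$ are Osgood metrics.
\end{itemize}
If \eqref{eq:equal} holds, then $s_1=s_2$, and there is a bi-Lipschitz homeomorphism $\Phi:M_1\to M_2$ with $\Phi|_O=\mathrm{Id}$ and $\Phi^*g_2=g_1$ a.e.
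\end{thm}

Thus the local problem in all dimensions, and the global problem on surfaces, are settled for all measurable metrics. We do not know whether Theorem \ref{thm:global} holds for all measurable, or even all H\"older, metrics when $n\geq3$. The Osgood condition is sharp for the unique continuation theorem on which our proof rests. We do not claim that it is necessary for the inverse problem.

\subsection{Main ideas}

\subsubsection{Reconstruction on the measurement set}
Oscillating data as in \eqref{eq:data} go back to Brown \cite{B01} and Nakamura--Tanuma \cite{NT01}. In \cite{CR25} they are the boundary values of approximate solutions of an extension problem, whose construction uses derivatives of $g$. We use instead that, at a Lebesgue point, $u_N$ is an approximate eigenfunction of $P$ in the weak sense. The spectral theorem then gives the limits.

\subsubsection{Unique continuation below Lipschitz regularity}
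The global result needs the following extension of Tataru's theorem \cite{Tat95}. We write $X=(t,x)\in\R^{1+n}$.

\begin{thm}[Unique continuation for waves]\label{thm:ucp}
Let $\Omega\subset\R^{1+n}$ be open. Let $\rho(x)>0$ and the symmetric positive definite matrix $A(x)$ be independent of $t$ and have an Osgood modulus of continuity. Let $u\in H^1_{\rm loc}(\Omega)$ be a weak solution of $\rho\,\p_t^2u=\nabla_x\cdot A\nabla_xu$. Let $\Psi\in C^1(\Omega;\R)$ and $X_0\in\Omega$ satisfy
\[
\Psi(X_0)=0,\qquad\rho\,(\p_t\Psi)^2\neq A\nabla_x\Psi\cdot\nabla_x\Psi\quad\text{at }X_0.
\]
If $u=0$ in $\{\Psi<0\}$, then $u=0$ near $X_0$.
\end{thm}

For $n\geq3$ and concave moduli violating \eqref{eq:osgood}, the conclusion fails already for solutions independent of $t$, by the examples of Mandache \cite{Man98}.

The proof shows that averaging a solution over a time interval of length $2/\tau$ contracts a Carleman-weighted norm. Repeated averaging carries a bound $e^{-\tau}$ forward by a distance comparable to $\delta$, at the price of replacing it by $e^{-r\tau}$ with a fixed $r<1$. This works whenever $\omega(\delta\tau^{-1/2})\ll\tau^{-1/2}$. Condition \eqref{eq:osgood} makes the sum of the admissible distances for $\tau=r^{-j}$ diverge.

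\subsubsection{Returning to the manifold}
The boundary control method usually separates points by their distances to a known set. This can fail if geodesics branch. We consider the algebra of all functions which the data identify on the two manifolds. Its level sets are equidistant, and they are points in $O$. An elementary lemma, valid for every continuous metric, shows that they are then points everywhere. On surfaces we use complex analysis instead of waves.

\subsection{Applications}
The same arguments solve Gel'fand's inverse problem in these classes. Let $p_t(x,y)$ be the kernel of $e^{-tP}$ with respect to $dV_g$.

\begin{thm}[Heat kernel data]\label{thm:heat}
Let $g_1,g_2$ be as in Theorem \ref{thm:global}, satisfying (i) or (ii). If $p^1_t=p^2_t$ on $O\times O$ for all $t>0$, then there is a bi-Lipschitz homeomorphism $\Phi:M_1\to M_2$ with $\Phi|_O=\mathrm{Id}$ and $\Phi^*g_2=g_1$ a.e.
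\end{thm}

\subsection{Relation to the literature}
The fractional Calder\'on problem originates in \cite{GSU20}. On closed manifolds it was studied in \cite{F21} and solved for smooth metrics in \cite{FGKU21}; see \cite{R23} for an approach by extension. Recently, Feizmohammadi, Krupchyk and Uhlmann \cite{FKU26} recovered a smooth metric together with a potential, without assuming $g|_O$ to be known. Unknown orders for a known principal matrix are treated in \cite{LL26}. Our passage to the heat kernel is the moment argument of \cite{GU21,FGKU21}, in a weak formulation.

Gel'fand's problem was solved for smooth metrics in \cite{BK92,Tat95} (see \cite{HLOS18} for interior data), and for metrics in the Zygmund class $C^2_*$ in \cite{AKKLT04}. The closest result to Theorem \ref{thm:heat} is due to Honda and Lu \cite{HL26}. It covers Lipschitz metrics with a synthetic lower Ricci bound, which in particular prevents geodesics from branching. It also covers singular spaces, which we do not consider. On manifolds, Theorem \ref{thm:heat} removes the curvature bound and goes below Lipschitz regularity. Algebras generated by distance functions were used in the boundary control method in \cite{BD14}. Lemma \ref{lem:partition} is a metric relative of Newman's theorem on periodic maps \cite{New31}.

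For elliptic equations, unique continuation under the Osgood condition is due to Tarama \cite{Tar97}; see Jeznach \cite{Jez25} for strong unique continuation. For waves, the lowest regularity previously reached in Tataru's theorem is, to our knowledge, Lipschitz; see \cite{HL26}. Iterating local estimates for the low time frequencies of a wave is an idea of \cite{BKL16,LL19}. Our repeated averages are Ehrenpreis' cut-off functions.

On surfaces we follow \cite{LU01,Bel03} in recovering the conformal structure from harmonic functions. Measurable anisotropic conductivities in the plane were treated in \cite{APL05}, and their fractional powers with exterior data in \cite{GU21}. In dimension three, non-uniqueness in the local Calder\'on problem for measurable conductivities has been announced in \cite{OAI26}. That result concerns a single frequency and does not decide the question left open above.

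\subsection{Outline of the article}
Section \ref{sec:prelim} collects standard facts. Theorem \ref{thm:local} and its corollaries are proved in Section \ref{sec:local}, and Theorem \ref{thm:ucp} in Section \ref{sec:ucp}. Section \ref{sec:global} contains the proofs of Theorems \ref{thm:global} and \ref{thm:heat}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Sets and notation}
We write $B_r(X)$ for Euclidean balls and $B_r=B_r(0)$. On $M$, the symbols $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(M,dV_g)$, and $L^2(W)$ is the subspace of functions vanishing a.e.\ outside $W$. Adapted charts exist around every point of $O$: if $dm=\theta\,dx$, replace $x_1$ by $\int\theta\,dx_1$. For a continuous metric, $d$ is the Riemannian distance and $W_T=\{x:d(x,W)<T\}$.

\subsection{Heat and wave propagation}
For a measurable metric, $P$ has discrete spectrum and its kernel consists of the constants. The heat kernel $p_t$ is symmetric and continuous on $M\times M$ \cite{SC92}. If $\psi$ is Lipschitz with $|d\psi|_g\leq1$ a.e., $\psi=0$ on $\supp f$ and $\psi\geq\delta>0$ on $W$, then the Davies--Gaffney estimate \cite{Dav92} gives
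\begin{equation}\label{eq:DG}
\|e^{-tP}f\|_{L^2(W)}\leq e^{-\delta^2/(4t)}\|f\|.
\end{equation}
If $g$ is continuous, we may take $\psi=d(\cdot,\supp f)$. In this form, \eqref{eq:DG} is equivalent to finite speed of propagation \cite{Sik04}:
\begin{equation}\label{eq:speed}
\supp\cos(t\sqrt P)f\subset\{x:d(x,\supp f)\leq|t|\}.
\end{equation}

\section{Boundary Reconstruction for Measurable Metrics}\label{sec:local}

\begin{proof}[Proof of Theorem \ref{thm:local}]
In the chart let $A=\rho g^{-1}$, and let $A_0,\rho_0$ be the Lebesgue values at $x_0$. Put $\mu_0=g(x_0)^{-1}\alpha\cdot\alpha>0$, so that $(G\alpha\cdot\alpha)^s=\rho_0\mu_0^s$. Put also $P_N=N^{-2}P$. Since $g$ is bounded and $x_0$ is a Lebesgue point,
\[
\eps_N:=N^{-\frac12}+\Big(N^{\frac n2}\int_{B_{1/\sqrt N}(x_0)}|g-g(x_0)|^2dx\Big)^{\frac12}\longrightarrow0.
\]

\emph{Step 1: An approximate eigenfunction.} For $\psi\in H^1(M)$,
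\begin{align*}
N^{-2}\E(u_N,\psi)-\mu_0(u_N,\psi)={}&N^{-2}\int(A-A_0)\nabla u_N\cdot\nabla\bar\psi\,dx-\mu_0\int(\rho-\rho_0)u_N\bar\psi\,dx\\
&-\int\big(N^{-2}\nabla\cdot A_0\nabla u_N+\mu_0\rho_0u_N\big)\bar\psi\,dx.
\end{align*}
We have $|u_N|+N^{-1}|\nabla u_N|\leq CN^{n/4}$. Since $A_0\alpha\cdot\alpha=\mu_0\rho_0$, the bracket in the last integral is $O(N^{n/4-1/2})$. All integrands are supported in $B_{1/\sqrt N}(x_0)$. Hence the left hand side is at most $C\eps_N\|(1+P_N)^{1/2}\psi\|$ in modulus. By duality, the spectral measure $\nu_N$ of $P_N$ at $u_N$ satisfies
\[
\int_0^\infty\frac{(\mu-\mu_0)^2}{1+\mu}\,d\nu_N(\mu)\leq C\eps_N^2.
\]
Its total mass $\|u_N\|^2$ tends to $\rho_0$. Let $F$ be continuous on $[0,\infty)$ with $|F(\mu)|\leq C(1+\mu)$. For each $\delta>0$ we have $|F(\mu)-F(\mu_0)|\leq\delta+C_\delta(\mu-\mu_0)^2/(1+\mu)$. Therefore
\begin{equation}\label{eq:F}
\int F\,d\nu_N\longrightarrow\rho_0F(\mu_0).
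\end{equation}
The choice $F(\mu)=\mu^s$ gives the limit for $\tilde L_{s,O}$.

\emph{Step 2: Negative powers.} Let $v_N=f_N/\rho$, so that $N^{2s}\langle\bar L_{s,O}f_N,f_N\rangle=(P_N^{-s}v_N,v_N)$. As $f_N-u_N=O(N^{n/4-1/2})$, we have $\|v_N-u_N/\rho_0\|\leq C\eps_N$. Apply \eqref{eq:F} to the bounded function $F_\delta(\mu)=\max\{\mu,\delta\}^{-s}$ with $0<\delta<\mu_0$. This yields
\[
(F_\delta(P_N)v_N,v_N)\longrightarrow\rho_0^{-1}\mu_0^{-s}.
\]
Integration by parts gives $|(v_N,\psi)|\leq N^{-1}\int|u_N||\nabla\psi|\,dx\leq CN^{-1}\E(\psi,\psi)^{1/2}$. Thus $v_N\perp1$ and $(P_N^{-1}v_N,v_N)\leq C$. Since $0\leq\mu^{-s}-F_\delta(\mu)\leq\delta^{1-s}\mu^{-1}$, replacing $F_\delta(P_N)$ by $P_N^{-s}$ causes an error of at most $C\delta^{1-s}$, uniformly in $N$. Letting $\delta\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unique}]
Almost every $x_0\in O$ is a Lebesgue point of both metrics. In the first two cases of \eqref{eq:equal}, the limits in Theorem \ref{thm:local} are finite and non-zero, which forces $s_1=s_2=:s$. Then $G_1=G_2$ at $x_0$. Since $\det G=\det(g(x_0))^{\frac n{2s}-1}$ and $n>2s$, formula \eqref{eq:invert} holds, and so $g_1(x_0)=g_2(x_0)$.

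In the third case the functionals $f\mapsto\int f\,dV_{g_j}$ have the same kernel in $C_c^\infty(O)$. Hence $\rho_1=c\rho_2$ for a constant $c>0$. For $f\in C^\infty_{c,\diamond}(O)$, we approximate $f/\rho_1$ in $L^2$ by elements of the common domain and obtain $\bar L^1_{s_1,O}=c^{-1}\bar L^2_{s_2,O}$. Theorem \ref{thm:local} gives $s_1=s_2=s$ and
\[
\rho_1^{-1}(g_1^{-1}\alpha\cdot\alpha)^{-s}=(c\rho_2)^{-1}(g_2^{-1}\alpha\cdot\alpha)^{-s}
\]
at $x_0$ for all $\alpha$. Thus $g_1=g_2$ a.e.\ in $O$, and $c=1$. In particular, the third case implies the first.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stab}]
Let $x_0$ be a Lebesgue point of both metrics. In adapted charts $\det g_0=1$, so there is such a chart with $g_0(x_0)=I$. Apply Theorem \ref{thm:local} to $g_0$, $g_1$ and $g_2$. We get
\[
|(G_1\alpha\cdot\alpha)^{-s}-(G_2\alpha\cdot\alpha)^{-s}|\leq\|\bar L^1_{s,O}-\bar L^2_{s,O}\|_{-s}\quad\text{for all }\alpha\in\mathbb S^{n-1},
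\]
and the analogous bound for $\tilde L_{s,O}$. The eigenvalues of $G_1,G_2$ lie in a compact subinterval of $(0,\infty)$ which depends only on $n,s,\Lambda$. On this interval $y\mapsto y^{\pm s}$ is bi-Lipschitz. On the symmetric matrices with spectrum in it, the map \eqref{eq:invert} is Lipschitz. The claim follows.
\end{proof}

\begin{rmk}
For $O=M_1=M_2$ the bound for $\bar L_{s,O}$ can be reversed, so the norm on its left is the optimal one. Indeed,
\[
\langle\bar L_{s,O}f,f\rangle=\frac{\sin\pi s}{\pi}\int_0^\infty z^{-s}\sup_{u\in H^1(M)}\big(2\operatorname{Re}\langle f,u\rangle-\E(u,u)-z\|u\|^2\big)\,dz.
\]
If $e^{-\eps}g_1\leq g_2\leq e^\eps g_1$, these quantities for $g_1$ and $g_2$ therefore differ by a factor of at most $e^{(1+n/2)\eps}$. Comparing in the same way with $g_0$ gives $\|\bar L^1_{s,O}-\bar L^2_{s,O}\|_{-s}\leq C\|g_1-g_2\|_{L^\infty(M)}$.
\end{rmk}

\section{Unique Continuation for Waves with Osgood Coefficients}\label{sec:ucp}

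In this section functions are real, $\nabla$ is the gradient in $X=(t,x)$, and
\[
\ba=\diag(-\rho,A),\qquad\Box_\ba=\nabla\cdot\ba\nabla.
\]
We fix $\Lambda\geq1$ and a unit vector $\zeta\in\R^{1+n}$, and we consider coefficients with
\begin{equation}\label{eq:coeff}
\Lambda^{-1}\leq\rho\leq\Lambda,\qquad\Lambda^{-1}I\leq A\leq\Lambda I,\qquad|\ba\zeta\cdot\zeta|\geq\Lambda^{-1}.
\end{equation}
For parameters $\lambda\geq2$ and $\tau\geq1$ put
\[
\phi(X)=-\zeta\cdot X+\frac\lambda2(\zeta\cdot X)^2-\frac12|X|^2,\qquad R=\frac1{16\Lambda^2\lambda},\qquad\|h\|_{\phi,E}=\|e^{\tau\phi}h\|_{L^2(E)}.
\]
We omit $E$ if it is the whole space. On $B_{4R}$ we have
\begin{equation}\label{eq:grad}
|\nabla\phi+\zeta|\leq\tfrac14\Lambda^{-2},\qquad|\nabla\phi|\leq2.
\end{equation}
Constants $C$ depend only on $n$ and $\Lambda$. ``Large $\tau$'' means $\tau\geq\tau_0(n,\Lambda,\lambda)$.

\subsection{A Carleman estimate with loss}

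\begin{lem}\label{lem:carleman}
There is $\lambda_0=\lambda_0(n,\Lambda)$ such that the following holds for $\lambda\geq\lambda_0$ and large $\tau$. Let $\ba$ be constant and satisfy \eqref{eq:coeff}. If $h\in H^1$ and $f,F\in L^2$ are supported in $B_{2R}$ and $\Box_\ba h=f+\nabla\cdot F$, then
\[
\lambda\tau^2\|h\|_\phi^2\leq C\big(\|\nabla h\|_\phi^2+\tau^{-1}\|f\|_\phi^2+\lambda\tau\|F\|_\phi^2\big).
\]
\end{lem}

\begin{proof}
\emph{Step 1: Smooth functions.} Let $h\in C_c^\infty(B_{3R})$ and $w=e^{\tau\phi}h$. Put $Z_j=\p_j-\tau\p_j\phi$, with adjoint $Z_j^*=-\p_j-\tau\p_j\phi$, and let $q(\xi)=\ba\xi\cdot\xi$. Then $q(Z)w=e^{\tau\phi}\Box_\ba h$. The $Z_j$ commute, and $[Z_j^*,Z_k]=2\tau\p_j\p_k\phi$ is constant. Moving every $Z^*$ to the right in $q(Z^*)q(Z)$ gives Tr\`eves' identity \cite{Tre59}, with norms in $L^2(\R^{1+n})$:
\[
\|q(Z)w\|^2=\|q(Z^*)w\|^2+8\tau\int\phi''\ba Z^*w\cdot\ba Z^*w\,dX+8\tau^2\tr\big((\ba\phi'')^2\big)\|w\|^2.
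\]
As $\phi''=\lambda\zeta\otimes\zeta-I$, we infer
\[
8\lambda\tau\|\ba\zeta\cdot Z^*w\|^2\leq\|\Box_\ba h\|_\phi^2+C\tau\|Z^*w\|^2+C\lambda^2\tau^2\|w\|^2.
\]
By \eqref{eq:coeff} and \eqref{eq:grad}, the function $\ba\zeta\cdot\nabla\phi$ has a fixed sign on $B_{4R}$ and modulus at least $1/(2\Lambda)$. Since
\[
\int(\ba\zeta\cdot Z^*w)\,w\,dX=-\tau\int(\ba\zeta\cdot\nabla\phi)\,w^2\,dX,
\]
we get $\|\ba\zeta\cdot Z^*w\|\geq\tau\|w\|/(2\Lambda)$. Moreover, $Z^*w=-e^{\tau\phi}\nabla h-2\tau w\nabla\phi$. Altogether,
\[
\lambda\tau^3\|h\|_\phi^2\leq C\big(\|\Box_\ba h\|_\phi^2+\tau\|\nabla h\|_\phi^2+(\tau^3+\lambda^2\tau^2)\|h\|_\phi^2\big).
\]
For $\tau\geq\lambda^2$ and $\lambda\geq\lambda_0$ the last term is absorbed. Hence
\begin{equation}\label{eq:smooth}
\lambda\tau^2\|h\|_\phi^2\leq C\big(\tau^{-1}\|\Box_\ba h\|_\phi^2+\|\nabla h\|_\phi^2\big).
\end{equation}

\emph{Step 2: Mollification.} Let $J$ be a standard mollification at the scale $\eps=\lambda^{-1/2}\tau^{-1}$, which is less than $R$ for large $\tau$. On $B_{4R}$, the weight $e^{\tau\phi}$ changes by a factor of at most $e^2$ over the distance $\eps$. For $h$ as in the lemma, this gives
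\[
\|\Box_\ba Jh\|_\phi\leq C\big(\|f\|_\phi+\eps^{-1}\|F\|_\phi\big),\qquad\|\nabla Jh\|_\phi+\eps^{-1}\|h-Jh\|_\phi\leq C\|\nabla h\|_\phi.
\]
Now apply \eqref{eq:smooth} to $Jh$ and use $\eps^{-2}=\lambda\tau^2$.
\end{proof}

\subsection{Averaging in time}
Let
\[
S_\tau u(t,x)=\frac\tau2\int_{-1/\tau}^{1/\tau}u(t+t',x)\,dt'.
\]
In this subsection $\ba$ is independent of $t$, satisfies \eqref{eq:coeff} on $B_1$, and obeys
\begin{equation}\label{eq:osc}
|\ba(X)-\ba(Y)|\leq(\lambda\tau)^{-\frac12}\qquad\text{for }X,Y\in B_1,\ |X-Y|\leq\tau^{-\frac12}.
\end{equation}

\begin{prop}\label{prop:contract}
There is $\lambda=\lambda(n,\Lambda)$ such that, for large $\tau$, every weak solution $u\in H^1(B_{2R})$ of $\Box_\ba u=0$ satisfies
\[
\|S_\tau u\|_{\phi,B_R}\leq e^{-10}\|u\|_{\phi,B_{2R}}.
\]
\end{prop}

\begin{proof}
Let $\lambda\geq\lambda_0$ and $v=S_\tau u$. Since $\ba$ is independent of $t$, the function $v$ is a weak solution in $B_{7R/4}$. We have $\p_tv=\frac\tau2\big(u(t+\frac1\tau,x)-u(t-\frac1\tau,x)\big)$, so \eqref{eq:grad} gives
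\[
\tau\|v\|_{\phi,B_{7R/4}}+\|\p_tv\|_{\phi,B_{7R/4}}\leq C\tau\|u\|_{\phi,B_{2R}}.
\]
Test the equation with $\psi^2v$, where $\psi\in C_c^\infty(B_{7R/4})$. As $\ba\nabla v\cdot\nabla v\geq\Lambda^{-1}|\nabla v|^2-2\Lambda(\p_tv)^2$, we obtain $\|\psi\nabla v\|\leq C(\|\psi\p_tv\|+\|v\nabla\psi\|)$. Take $\psi=\chi e^{\tau\phi}$, with a cut-off $\chi$ equal to one on $B_{3R/2}$ and $|\nabla\chi|\leq\tau$. Then
\begin{equation}\label{eq:cacc}
\tau\|v\|_{\phi,B_{3R/2}}+\|\nabla v\|_{\phi,B_{3R/2}}\leq C\tau\|u\|_{\phi,B_{2R}}.
\end{equation}

Next, choose balls $Q_\nu=B_{\tau^{-1/2}}(X_\nu)\subset B_{3R/2}$ with overlap at most $C$, and $\theta_\nu\in C_c^\infty(Q_\nu)$ such that $\sum\theta_\nu^2=1$ on $B_R$ and $|\nabla^k\theta_\nu|\leq C\tau^{k/2}$ for $k\leq2$. Put $\ba_\nu=\ba(X_\nu)$ and $F_\nu=(\ba_\nu-\ba)\nabla v$. Then $\Box_{\ba_\nu}v=\nabla\cdot F_\nu$, and hence
\[
\Box_{\ba_\nu}(\theta_\nu v)=f_\nu+\nabla\cdot(\theta_\nu F_\nu),\qquad f_\nu=2\ba_\nu\nabla\theta_\nu\cdot\nabla v+v\,\Box_{\ba_\nu}\theta_\nu-\nabla\theta_\nu\cdot F_\nu.
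\]
On $Q_\nu$, condition \eqref{eq:osc} gives $\lambda\tau|F_\nu|^2\leq|\nabla v|^2$ and $\tau^{-1}f_\nu^2\leq C(|\nabla v|^2+\tau v^2)$. By Lemma \ref{lem:carleman},
\[
\lambda\tau^2\|\theta_\nu v\|_\phi^2\leq C\big(\|\nabla v\|_{\phi,Q_\nu}^2+\tau\|v\|_{\phi,Q_\nu}^2\big).
\]
Summing over $\nu$ and using \eqref{eq:cacc}, we find $\lambda\|v\|_{\phi,B_R}^2\leq C\|u\|_{\phi,B_{2R}}^2$. As $C$ does not depend on $\lambda$, we may choose $\lambda\geq Ce^{20}$.
\end{proof}

From now on $\lambda$ has this value, and we put $r=R^2/100$.

\begin{lem}\label{lem:step}
Let $\tau$ be large, $K=\lfloor r\tau\rfloor$ and $B_1^-=\{X\in B_1:\zeta\cdot X<-r\}$. Every weak solution $u\in H^1(B_1)$ of $\Box_\ba u=0$ satisfies
\[
\|S_\tau^Ku\|_{L^2(B_r)}\leq e^{-4r\tau}\big(\|u\|_{L^2(B_1)}+e^\tau\|u\|_{L^2(B_1^-)}\big).
\]
\end{lem}

\begin{proof}
Normalize the bracket to be one. For $0\leq k\leq K$, the function $u_k=S_\tau^ku$ is an average of time translates of $u$ by at most $r$. It is therefore a solution in $B_{2R}$, with
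\[
\|u_k\|_{L^2(B_{2R})}\leq1,\qquad\|u_k\|_{L^2(B_{2R}\cap\{\zeta\cdot X<-2r\})}\leq e^{-\tau}.
\]
On $B_{2R}$ we have $|\phi|\leq2|X|\leq\frac14$ and $\lambda|\zeta\cdot X|\leq1$. The latter bound shows that $\phi\leq3r-\frac12|X|^2$ wherever $\zeta\cdot X\geq-2r$. Since $R^2/2=50r$, it follows that
\[
\|u_0\|_{\phi,B_R}\leq2e^{3r\tau},\qquad\|u_k\|_{\phi,B_{2R}\setminus B_R}\leq2e^{-47r\tau}.
\]
By Proposition \ref{prop:contract}, $\|u_{k+1}\|_{\phi,B_R}\leq e^{-10}\big(\|u_k\|_{\phi,B_R}+2e^{-47r\tau}\big)$ for $k<K$. Hence
\[
\|u_K\|_{\phi,B_R}\leq2e^{3r\tau-10K}+e^{-47r\tau}\leq Ce^{-7r\tau}.
\]
Finally, $\phi\geq-2r$ on $B_r$, and $Ce^{-5r\tau}\leq e^{-4r\tau}$ for large $\tau$.
\end{proof}

\subsection{Iteration and proof of Theorem \ref{thm:ucp}}

\begin{proof}[Proof of Theorem \ref{thm:ucp}]
\emph{Step 1: Set-up.} We may assume that $u$ is real, that $X_0=0$, and that $\zeta=\nabla\Psi(0)$ is a unit vector. After adding $|X|^2$ to $\Psi$, we have
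\begin{equation}\label{eq:supp}
\Psi(X)\geq|X|^2\quad\text{on }\supp u.
\end{equation}
Choose $\Lambda$ so that \eqref{eq:coeff} holds near $0$. This fixes $\lambda$ and $r$. Then choose $b\in(0,1)$ with $\overline{B_{4b}}\subset\Omega$, such that \eqref{eq:coeff} and $|\nabla\Psi-\zeta|\leq r/2$ hold on $B_{4b}$. Let $\omega$ be an Osgood modulus for $\ba$, normalize $\|u\|_{L^2(B_{4b})}\leq1$, and put
\[
c_*=b^2/144,\qquad\Omega_c=B_{2b}\cap\{\Psi<c\}.
\]

Let $0\leq c\leq c_*$, and let $\kappa$ be a probability measure on $[-4c,4c]$. The convolution in time $\kappa*u$ is a weak solution in $B_{3b}$, with $L^2$ norm at most one. Moreover,
\begin{equation}\label{eq:outer}
\kappa*u=0\quad\text{in }\Omega_c\setminus B_{b/2}.
\end{equation}
Indeed, let $X'$ be a time translate by at most $4c$ of a point of this set. Then $\Psi(X')<9c\leq b^2/16\leq|X'|^2$, so $X'\notin\supp u$ by \eqref{eq:supp}.

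\emph{Step 2: One step forward.} Call $\delta$ \emph{admissible} for $\tau$ if
\[
0<\delta\leq b,\qquad\omega(\delta\tau^{-1/2})\leq(\lambda\tau)^{-1/2}.
\]
Let $\tau$ be large, let $\delta$ be admissible, and suppose that $c'=c+r\delta/4\leq c_*$. Let $\kappa'$ be the convolution of $\kappa$ with $\lfloor r\tau\rfloor$ copies of the uniform distribution on $[-\delta/\tau,\delta/\tau]$. It is supported in $[-4c',4c']$. We claim that
\begin{equation}\label{eq:claim}
\|\kappa*u\|_{L^2(\Omega_c)}\leq e^{-\tau}\quad\Longrightarrow\quad\|\kappa'*u\|_{L^2(\Omega_{c'})}\leq e^{-r\tau}.
\end{equation}

Let $\{Y_i\}$ be a maximal $r\delta/4$-separated subset of $E=\{Y\in B_b:\Psi(Y)\leq c\}$. If $X\in\Omega_{c'}\cap B_{b/2}$, then $X-\frac{r\delta}2\zeta\in E$. So the balls $B_{r\delta}(Y_i)$ cover $\Omega_{c'}\cap B_{b/2}$. The balls $B_\delta(Y_i)$ lie in $B_{2b}$, and their overlap is bounded in terms of $n$ and $r$. Since $|\nabla\Psi-\zeta|\leq r/2$, we have $Y_i+\delta B_1^-\subset\Omega_c$.

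The rescaled coefficient $\ba(Y_i+\delta\,\cdot)$ satisfies \eqref{eq:osc}, because $\delta$ is admissible. Lemma \ref{lem:step} therefore gives
\[
\|\kappa'*u\|^2_{L^2(B_{r\delta}(Y_i))}\leq2e^{-8r\tau}\Big(\|\kappa*u\|^2_{L^2(B_\delta(Y_i))}+e^{2\tau}\|\kappa*u\|^2_{L^2(B_\delta(Y_i)\cap\Omega_c)}\Big).
\]
We sum over $i$ and use \eqref{eq:outer} for $\kappa'$ and $c'$. The result is $\|\kappa'*u\|^2_{L^2(\Omega_{c'})}\leq Ce^{-8r\tau}$, which proves \eqref{eq:claim}.

\emph{Step 3: The Osgood condition.} Let $\tau_j=r^{-j}$, and let $\ell_j$ be the largest number in $(0,1]$ with $\omega(\ell_j)\leq(\lambda\tau_j)^{-1/2}$. Then $\ell_j\downarrow0$, and $1/\omega\leq(\lambda\tau_{j+1})^{1/2}$ on $(\ell_{j+1},\ell_j]$. For every $J$,
\[
\infty=\int_0^{\ell_J}\frac{d\ell}{\omega(\ell)}\leq\Big(\frac\lambda r\Big)^{\frac12}\sum_{j\geq J}\ell_j\tau_j^{1/2}.
\]
Every positive $\delta\leq\min\{b,\ell_j\tau_j^{1/2}\}$ is admissible for $\tau_j$, and the sum of these upper bounds diverges. Hence, for each large $J$, there are $J'>J$ and numbers $\delta_j$ admissible for $\tau_j$ such that $\sum_{J<j\leq J'}r\delta_j/4=c_*$.

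Start with $c=0$ and the Dirac measure $\kappa$ at zero. Since $u=0$ in $\Omega_0$, we can apply \eqref{eq:claim} successively for $j=J',J'-1,\dots,J+1$. We obtain a probability measure $\kappa_J$ on $[-4c_*,4c_*]$ with
\[
\|\kappa_J*u\|_{L^2(\Omega_{c_*})}\leq e^{-\tau_J}.
\]
It has mean zero and variance at most $\sum_{J<j\leq J'}r\tau_j(\delta_j/\tau_j)^2\leq\sum_{j>J}r^j$. Therefore $\kappa_J*u\to u$ in $L^2(B_{2b})$ as $J\to\infty$. Thus $u=0$ in $\Omega_{c_*}$, which is a neighbourhood of $0$.
\end{proof}

\begin{cor}\label{cor:control}
Let $g$ be an Osgood metric on $M$, let $W\subset M$ be open and non-empty, and let $T>0$. Then
\[
L^2(W_T)=\overline{\operatorname{span}}\big\{\cos(t\sqrt P)f:\ |t|<T,\ f\in L^2(W)\big\}.
\]
\end{cor}

\begin{proof}
By \eqref{eq:speed}, the right hand side is contained in the left. It remains to show that if $\cos(t\sqrt P)h=0$ in $W$ for $|t|<T$, then $h=0$ in $W_T$. Let $u$ be the mollification in time of $\cos(t\sqrt P)h$ at a small scale $\eps$. Then $u\in C^\infty(\R;H^1(M))$ solves the wave equation and vanishes in $\{|t|<T-\eps\}\times W$. It suffices to prove that $(0,x_0)\notin\supp u$ for $x_0\in W_{T-2\eps}$, and then to let $\eps\to0$.

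Suppose that $(0,x_0)\in\supp u$. Since $g$ is continuous, there are $y\in W$ and a smooth metric $g'\geq g$ whose distance satisfies $d'(x_0,y)<T-2\eps$. The function $\Theta=\sqrt{t^2+\eps^2}+d'(x,y)$ attains its minimum over $\supp u$ at some point $(t_1,x_1)$. We have $|t_1|\leq\Theta(0,x_0)<T-\eps$, and so $x_1\neq y$. Choose $z\neq x_1$ on a minimizing $g'$-geodesic from $x_1$ to $y$, so close to $x_1$ that $d'(\cdot,z)$ is smooth near $x_1$. Then
\[
\Psi=\sqrt{t^2+\eps^2}+d'(x,z)+d'(z,y)-\Theta(t_1,x_1)
\]
is non-negative on $\supp u$ and vanishes at $(t_1,x_1)$. At that point $|\p_t\Psi|<1=|d_x\Psi|_{g'}\leq|d_x\Psi|_g$. Theorem \ref{thm:ucp}, with $\rho=\sqrt{\det g}$ and $A=\rho g^{-1}$, gives $(t_1,x_1)\notin\supp u$. This is a contradiction.
\end{proof}

\section{Proof of the Global Results from Theorems \ref{thm:global} and \ref{thm:heat}}\label{sec:global}

\subsection{From the fractional data to the heat kernel}
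The following proposition reduces Theorem \ref{thm:global} to Theorem \ref{thm:heat}.

\begin{prop}\label{prop:heat}
Let $g_1,g_2$ be measurable metrics. If \eqref{eq:equal} holds, then $p_t^1=p_t^2$ on $O\times O$ for all $t>0$. Conversely, this equality of heat kernels implies $g_1=g_2$ a.e.\ in $O$.
\end{prop}

\begin{proof}
The converse follows from Corollary \ref{cor:unique}, because
\[
\bar L_{s,O}f=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}\int_Op_t(\cdot,y)f(y)\,dm(y)\,dt.
\]
Now assume \eqref{eq:equal}. By Corollary \ref{cor:unique} and its proof, $s_1=s_2=s$, the metrics agree in $O$, and we may suppose that the operators $\bar L_{s,O}$ or the operators $\tilde L_{s,O}$ agree. For $f\in C_c^\infty(O)$ let $w(t)=(e^{-tP_1}f-e^{-tP_2}f)|_O$. Then
\begin{equation}\label{eq:heateq}
\frac d{dt}(w(t),\psi)=-\E(w(t),\psi)\qquad\text{for }\psi\in H^1\text{ with compact support in }O.
\end{equation}

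\emph{Step 1: Disjoint supports.} Let $\int f\,dV_g=0$, and let $W\Subset O\setminus\supp f$ be open. By \eqref{eq:DG} and the spectral gap, $\|w(t)\|_{L^2(W)}\leq Ce^{-c(t+1/t)}$ for some $c>0$. Also $\|w'(t)\|_{L^2(O)}\leq C/t$. Taking $\psi=\chi^2w(t)$ in \eqref{eq:heateq}, with $\chi\in C_c^\infty(W)$, we see that $\chi\,dw(t)$ obeys a bound of the same form as $w(t)$, with a smaller $c$. So the moments
\[
w_k=\int_0^\infty t^{\beta-k}w(t)\,dt,\qquad k=0,1,2,\dots,
\]
belong to $H^1_{\rm loc}(W)$ for every $\beta\in\R$.

If the operators $\bar L_{s,O}$ agree, we approximate $\rho f$ in $L^2$ by elements of $C^\infty_{c,\diamond}(O)$ and find $P_1^{-s}f=P_2^{-s}f$ in $O$. Thus $w_0=0$ in $W$ for $\beta=s-1$. If the operators $\tilde L_{s,O}$ agree, the formula $\mu^s=\Gamma(-s)^{-1}\int_0^\infty(e^{-t\mu}-1)t^{-1-s}dt$ gives $w_0=0$ in $W$ for $\beta=-1-s$. In both cases $\beta<0$. By \eqref{eq:heateq} and integration by parts in $t$,
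\[
\E(w_k,\psi)=(\beta-k)(w_{k+1},\psi)\qquad\text{for }\psi\in C_c^\infty(W).
\]
By induction all $w_k$ vanish in $W$. Hence all moments of the exponentially decaying function $y\mapsto y^{-\beta-2}w(1/y)|_W$ on $(0,\infty)$ vanish. Its Fourier transform is analytic near $\R$ and vanishes to infinite order at zero. So $w(t)=0$ in $W$ for all $t>0$.

\emph{Step 2: Conclusion.} Let $q_t=p_t^1-p_t^2$ on $O\times O$. By Step 1, for each $x\in O$ the function $q_t(x,\cdot)$ is orthogonal to all $f\in C_c^\infty(O\setminus\{x\})$ with mean zero. By continuity it is constant on $O$, and by symmetry $q_t\equiv c(t)$. For a general $f\in C_c^\infty(O)$, the function $w(t)=c(t)\int f\,dV_g$ is then constant in space. By \eqref{eq:heateq} it is also constant in time. Since $w(0)=0$, we conclude that $c\equiv0$.
\end{proof}

In the rest of this section we assume the hypotheses of Theorem \ref{thm:heat}. By Proposition \ref{prop:heat},
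\begin{equation}\label{eq:semigroup}
g_1=g_2\ \text{ in }O,\qquad e^{-tP_1}f=e^{-tP_2}f\ \text{ in }O\quad\text{for }f\in L^2(O),\ t\geq0.
\end{equation}

\subsection{Osgood metrics}

\begin{lem}\label{lem:partition}
Let $g$ be a continuous metric on $M$. Let $M$ be partitioned into non-empty compact sets, and denote by $F_x$ the one containing $x$. Assume that $d(\cdot,F_z)$ is constant on $F_x$ for all $x,z\in M$. If $F_x=\{x\}$ for all $x$ in a non-empty open set, then $F_x=\{x\}$ for all $x\in M$.
\end{lem}

\begin{proof}
We have $F_z=\{z\}$ if and only if $d(\cdot,z)$ is constant on every $F_x$. Hence the set $S$ of such $z$ is closed. Suppose that its interior $S^\circ$ is not $M$. As $M$ is connected, there is a coordinate ball in $S^\circ$ with a boundary point outside $S^\circ$. After an affine change of coordinates, this point is $0$, we have $g(0)=I$, and there is a basis of unit vectors $e_1,\dots,e_n$ with $re_i\in S$ for all small $r\geq0$. As $r\to0$,
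\begin{equation}\label{eq:flat}
d(x,y)=(1+o(1))|x-y|\qquad\text{uniformly for }x,y\in B_{2r}.
\end{equation}

\emph{Step 1: The sets $F_x$ are small.} Let $x\in\overline{B_r}$ and $y\in F_x$. Then $d(y,0)=d(x,0)$, so $y\in B_{2r}$ for small $r$. Also $d(y,re_i)=d(x,re_i)$. Squaring these identities and using \eqref{eq:flat}, we get $(x-y)\cdot e_i=o(r)$ for all $i$. Thus the Euclidean diameter $D(x)$ of $F_x$ is $o(r)$, uniformly on $\overline{B_r}$. The function $D$ is continuous there, since the Hausdorff distance of $F_x$ and $F_{x'}$ with respect to $d$ is at most $d(x,x')$.

\emph{Step 2: A contradiction.} Since $0\notin S^\circ$, there is $x_0\in B_{r/2}$ with $D(x_0)>0$. Let $x$ maximize $D(x)-\frac15|x-x_0|$ over $\overline{B_r}$, and put $\delta=D(x)$. Then $\delta>0$, $|x-x_0|\leq5\delta=o(r)$, and
\[
D(z)\leq\delta+\tfrac15|z-x|\qquad\text{for }z\in\overline{B_r}.
\]
Choose $a,b\in F_x$ with $|a-b|=\delta$, and let $z=b+4(b-a)$. Then $|z-x|\leq5\delta$, so $z\in B_r$ and $D(z)\leq2\delta$. Every $y\in F_z$ therefore satisfies $2\delta\leq|y-b|\leq6\delta$ and $(y-b)\cdot(b-a)\geq2\delta^2$. Consequently,
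\[
|y-a|^2\geq|y-b|^2+5\delta^2\geq\tfrac{41}{36}|y-b|^2.
\]
By \eqref{eq:flat}, $d(a,F_z)>d(b,F_z)$ for small $r$. This contradicts $a,b\in F_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:heat} in case (ii)]
\emph{Step 1: An intertwining operator.} The closed span of the functions $e^{-tP_j}f$, with $t\geq0$ and $f\in L^2(O)$, reduces $P_j$. In particular it is invariant under $\cos(t\sqrt{P_j})$. By Corollary \ref{cor:control} with large $T$, it equals $L^2(M_j)$. By \eqref{eq:semigroup}, the products $(e^{-tP_j}f,e^{-t'P_j}f')=(e^{-(t+t')P_j}f,f')$ do not depend on $j$. Hence $e^{-tP_1}f\mapsto e^{-tP_2}f$ extends to a unitary map $U:L^2(M_1)\to L^2(M_2)$ with
\[
UP_1U^*=P_2,\qquad Uf=f\quad\text{for }f\in L^2(O).
\]

\emph{Step 2: An algebra.} We identify functions with multiplication operators. Let $\A$ be the set of all $a\in C(M_1;\R)$ for which $a':=UaU^*$ belongs to $C(M_2;\R)$. This is a closed unital algebra, and $a\mapsto a'$ is an isometric homomorphism. Every real $a\in C_c(O)$ lies in $\A$ and satisfies $a'=a$, since $U$ is the identity on $L^2(O)$ and maps $L^2(M_1\setminus O)$ onto $L^2(M_2\setminus O)$.

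Let $a\in\A$ with $W=\{a>0\}\neq\emptyset$, and let $W'=\{a'>0\}$. The Borel functional calculus gives $UL^2(W)=L^2(W')$. By Corollary \ref{cor:control}, $UL^2(W_T)=L^2(W'_T)$ for all $T>0$. Since $d_1(\cdot,W)=\int_0^\infty(1-\mathbf 1_{W_T})\,dT$, we obtain
\begin{equation}\label{eq:dist}
d_1(\cdot,W)\in\A,\qquad d_1(\cdot,W)'=d_2(\cdot,W').
\end{equation}

\emph{Step 3: Separation of points.} Let $F_x=\{y\in M_1:a(y)=a(x)\text{ for all }a\in\A\}$. These compact sets partition $M_1$, and $F_x=\{x\}$ for $x\in O$. Fix $z\in M_1$ and $\eps>0$. By compactness, there is a finite sum $h=\sum_i(a_i-a_i(z))^2$ with $a_i\in\A$ such that $h\geq1$ outside $(F_z)_\eps$. The set $W=\{1-h>0\}$ satisfies $F_z\subset W\subset(F_z)_\eps$, so $|d_1(\cdot,W)-d_1(\cdot,F_z)|\leq\eps$. By \eqref{eq:dist} and the closedness of $\A$, we get $d_1(\cdot,F_z)\in\A$. In particular this function is constant on every $F_x$. Lemma \ref{lem:partition} shows that $\A$ separates points. By the Stone--Weierstrass theorem, $\A=C(M_1;\R)$.

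\emph{Step 4: The isometry.} By symmetry, $a\mapsto a'$ is an algebra isomorphism from $C(M_1;\R)$ onto $C(M_2;\R)$. So $a'\circ\Phi=a$ for a homeomorphism $\Phi:M_1\to M_2$. Taking $a\in C_c(O)$ shows that $\Phi|_O=\mathrm{Id}$. Every open set is now of the form $\{a>0\}$, so \eqref{eq:dist} reads $d_2(\Phi(x),\Phi(W))=d_1(x,W)$. Shrinking $W$ to a point, we see that $\Phi$ preserves distances. It is thus bi-Lipschitz. As the metrics are continuous, $\Phi^*g_2=g_1$ at every point where $\Phi$ is differentiable.
\end{proof}

\subsection{Measurable metrics on surfaces}
We use the following standard facts; see \cite{AIM09} and \cite{For81}. A measurable metric on a surface has quasiconformal isothermal charts, whose transition maps are holomorphic or antiholomorphic. These charts preserve null sets and the Dirichlet integral. Weak solutions of $\Delta_g\psi=0$ are exactly the functions which are harmonic in them. On a non-compact Riemann surface, holomorphic functions take arbitrary values on finite sets, and the holomorphic $1$-forms span an infinite dimensional space. Finally, an isomorphism over $\C$ between the fields of meromorphic functions of two compact connected Riemann surfaces is induced by a biholomorphic map.

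\begin{proof}[Proof of Theorem \ref{thm:heat} in case (i)]
Fix an isothermal disc $D\Subset O$, which is common to both metrics, and a point $p\in D$. Let $\mathcal H_j$ be the space of complex harmonic functions on $M_j\setminus\{p\}$.

\emph{Step 1: Transfer of harmonic functions.} We claim that there is a bijection $\psi\mapsto\psi'$ from $\mathcal H_1$ onto $\mathcal H_2$ with
\begin{equation}\label{eq:transfer}
\psi'=\psi\ \text{ in }O\setminus\{p\},\qquad\int_{M_1\setminus D}\psi\varphi\,dV_{g_1}=\int_{M_2\setminus D}\psi'\varphi'\,dV_{g_2}\quad\text{for }\psi,\varphi\in\mathcal H_1.
\end{equation}
Let $\Pi_j$ be the projection onto the constants. Letting $t\to\infty$ in \eqref{eq:semigroup} shows that $M_1$ and $M_2$ have the same area. For $k=1,2$ we have $P_j^{-k}=\int_0^\infty t^{k-1}(e^{-tP_j}-\Pi_j)\,dt$. Hence $P_1^{-k}f=P_2^{-k}f$ in $O$ for $f\in L^2(O)$.

Let $\ell$ be a bounded linear functional on $H^1$ with compact support in $O$ and $\ell(1)=0$. It acts on both manifolds. Let $v_j^\ell\in H^1(M_j)$ be the solution with mean zero of $\int\langle dv_j^\ell,du\rangle_{g_j}dV_{g_j}=\ell(u)$ for all $u\in H^1(M_j)$. Then
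\[
\int_{M_j}v_j^\ell\,h\,dV_{g_j}=\ell(P_j^{-1}h)\qquad\text{for }h\in L^2(M_j).
\]
The choice $h=f\in L^2(O)$ gives $v_1^\ell=v_2^\ell$ in $O$. The choice $h=P_j^{-1}f$ gives $P_1^{-1}v_1^\ell=P_2^{-1}v_2^\ell$ in $O$. For a second such functional $\ell^*$, the choice $h=v_j^{\ell^*}$ now shows that $\int_{M_j}v_j^\ell v_j^{\ell^*}dV_{g_j}$ does not depend on $j$.

Let $\chi\in C_c^\infty(D)$ equal one near $p$. For $\psi\in\mathcal H_1$ we can write $(1-\chi)\psi=v_1^\ell+c$, with $c$ constant and $\ell$ supported in $\supp\chi$. Then $\psi'=v_2^\ell+c+\chi\psi$ lies in $\mathcal H_2$ and satisfies \eqref{eq:transfer}. An element of $\mathcal H_j$ is determined by its values in $D\setminus\{p\}$. By symmetry, $\psi\mapsto\psi'$ is therefore a bijection.

\emph{Step 2: The conformal structure.} Let $\pi:\Sigma_j\to M_j$ be the orientation double cover. It is a compact Riemann surface with one or two components, and its deck transformation $\sigma$ is antiholomorphic. The set $\tilde D=\pi^{-1}(D)$ is common to $\Sigma_1$ and $\Sigma_2$ and meets every component. Put $\Sigma_j^\circ=\Sigma_j\setminus\pi^{-1}(p)$. We identify objects on $M_j$ with their lifts.

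If $\xi$ is a holomorphic $1$-form on $\Sigma_1^\circ$, then $\xi+\sigma^*\xi$ descends to a closed form on $M_1\setminus\{p\}$. If its periods vanish, then $\xi=\p\psi$ with $\psi\in\mathcal H_1$. This amounts to finitely many linear conditions on $\xi$. Given a meromorphic function $f$ on $\Sigma_1$, it also takes only finitely many linear conditions to ensure that $f\xi$ is holomorphic on $\Sigma_1^\circ$ and equals $\p\varphi$ with $\varphi\in\mathcal H_1$. We solve these conditions on each component and add the solutions. This gives $f=\p\varphi/\p\psi$, where $\p\psi$ does not vanish identically on any component.

The quotient $\p\varphi'/\p\psi'$ is meromorphic on $\Sigma_2^\circ$ and equals $f$ on $\tilde D\setminus\pi^{-1}(p)$. So it is meromorphic on $\Sigma_2$. By symmetry, the meromorphic functions on $\Sigma_1$ and on $\Sigma_2$ have the same restrictions to $\tilde D$. This gives an isomorphism of the two $\C$-algebras of meromorphic functions. Each is a product of fields, one for each component. Hence the isomorphism is induced by a biholomorphic map $\Sigma_1\to\Sigma_2$. This map is the identity on $\tilde D$, because meromorphic functions separate points. By analyticity it commutes with $\sigma$. It descends to a conformal homeomorphism $\Phi:M_1\to M_2$ with $\Phi|_D=\mathrm{Id}$.

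By analyticity again, $\psi'\circ\Phi=\psi$ for all $\psi\in\mathcal H_1$. So $\psi'(\Phi(x))=\psi'(x)$ for $x\in O\setminus\{p\}$. The space $\mathcal H_2$ contains $f+f\circ\sigma$ for every holomorphic $f$ on $\Sigma_2^\circ$, and hence separates points. Thus $\Phi|_O=\mathrm{Id}$.

\emph{Step 3: The area.} Let $\nu$ be the $\sigma$-invariant lift of the signed measure $V_{g_1}-\Phi^*V_{g_2}$. It is carried by the compact set $\Sigma_1\setminus\tilde D$. Let $f,h$ be holomorphic on $\Sigma_1^\circ$, and apply \eqref{eq:transfer} to $\psi=f+f\circ\sigma$ and $\varphi=h+h\circ\sigma$. We find
\[
\int\big(fh+f\cdot(h\circ\sigma)\big)\,d\nu=0.
\]
The choice $h=1$ shows that $\nu$ annihilates all holomorphic functions, and in particular $fh$. Hence $\int f\cdot(h\circ\sigma)\,d\nu=0$. Here $h\circ\sigma$ is an arbitrary antiholomorphic function on $\Sigma_1^\circ$. The Stone--Weierstrass theorem gives $\nu=0$.

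In the original charts $\Phi$ is quasiconformal, possibly reversing orientation, and $\Phi^*g_2=\gamma g_1$ a.e.\ for a positive function $\gamma$. Since $\Phi$ preserves area, $\gamma=1$ a.e. The weak derivatives of $\Phi$ and $\Phi^{-1}$ are then bounded, so $\Phi$ is bi-Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Corollary \ref{cor:unique} gives $s_1=s_2$. By Proposition \ref{prop:heat} the heat kernels agree on $O\times O$, and Theorem \ref{thm:heat} provides $\Phi$.
\end{proof}

\end{document}
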